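\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CAT}{\operatorname{CAT}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Spaces with unique barycenters]
{Topological regularity of spaces\\ with unique barycenters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected, locally compact space with locally unique barycenters is a manifold, modelled on a Euclidean space or on the Hilbert cube, exactly when all of its links have the same homotopy type. Neither curvature bounds nor geodesics are assumed. Homology manifolds in this class have only isolated singularities. For homology manifolds with boundary, of dimension at least five, we determine when the double is a manifold.
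\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
A \emph{cost} on a compact metric space $K$ is a continuous function $c:K\times K\to\R$ with two properties. For every Borel probability measure $\mu$ on $K$, the function
\[
f_\mu(y)=\int_K c(x,y)\,d\mu(x)
\]
has exactly one minimum point, the \emph{barycenter} of $\mu$. The barycenter of the Dirac measure at $x$ is $x$. The basic example is $c=d^2$ on a space with unique Fr\'echet means.

We call a metric space \emph{locally barycentric} if it is locally homeomorphic to open subsets of compact spaces with a cost. Locally compact spaces with an upper curvature bound belong to this class. So do Euclidean spaces and the Hilbert cube. Every point of a locally barycentric space has a \emph{link}, the stable homotopy type of its punctured neighborhoods (Subsection \ref{subsec:links}). Under an upper curvature bound, this is the homotopy type of the space of directions, \cite{Kr}.

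\begin{thm}\label{thm:main}
For a connected, locally barycentric space $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is a manifold modelled on some $\R^n$ or on the Hilbert cube.
\item Any two points of $X$ have homeomorphic pointed neighborhoods.
\item All links of $X$ have the same homotopy type.
\end{enumerate}
The Hilbert cube occurs exactly when the links are contractible.
\end{thm}

Thus manifolds are characterized, in all dimensions, by homogeneity and local uniqueness of barycenters. In particular, the conjecture of Bing and Borsuk \cite{BB} holds for locally barycentric spaces.

Quinn asked whether homology manifolds with an upper curvature bound have isolated singularities, \cite[Problem 7.2]{Qu}. Lytchak and Nagano proved that they do, \cite{LN}. The next theorem shows that uniqueness of barycenters alone is enough.

\begin{thm}\label{thm:quinn}
The non-manifold points of a locally barycentric homology $n$-manifold form a locally finite set. This set is empty if $n\le3$.
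\end{thm}

In the presence of a boundary the non-manifold set can be a line, even for a $\CAT(0)$ polyhedron (Example \ref{exmp:wild}). The regularity reappears after doubling.

\begin{thm}\label{thm:double}
Let $X$ be a locally barycentric homology $n$-manifold with boundary, $n\ge5$. The double of $X$ along its boundary is a topological manifold if and only if all links of $X$ are simply connected.
\end{thm}

In dimensions at least five, these results come from one general position theorem. It requires neither finite dimension nor duality.

\begin{thm}\label{thm:ddp}
A locally barycentric space all of whose links are $3$-connected has the disjoint disk property.
\end{thm}

\subsection{Comparison with earlier work}
For spaces with an upper curvature bound, Theorem \ref{thm:quinn} and the case of non-contractible links in Theorem \ref{thm:main} are due to Lytchak and Nagano \cite{LN}, and to Thurston \cite{Th} in dimension three. Fujioka and Gu \cite{FG1} extended the recognition theorem and the discreteness of the singular set to Busemann spaces and to spaces with consistent convex geodesic bicombings. The proofs in \cite{LN,FG1} use strainer maps. They depend on the extendability of geodesics, which is lost at a boundary.

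We work instead with the convex set of all functions $f_\mu$. It maps onto $K$ with convex fibers. This fact alone is not sufficient, since $\R^3$ has a decomposition into points and segments whose quotient is not a manifold, \cite{Ar}. The additional structure is a monotonicity: adding a function $u$ to $f$ can only lower the value of $u$ at the minimum point. A refinement of the Ewald--Larman--Rogers theorem \cite{ELR}, due to Fu, Pokorn\'y and Rataj \cite{FPR}, then provides a function with only countably many critical points. One such function suffices for Theorem \ref{thm:ddp}.

The use of barycenters to parametrize pieces of a singular space goes back to Kleiner \cite{Kl}. A related argument produces manifold points in Busemann G-spaces with convex balls, \cite{FG2}. The idea of confining the intersections of a disk to finitely many levels comes from the study of products with a line, see \cite{Da}, and from \cite[Section 6]{LN}. The infinite-dimensional case of Theorem \ref{thm:main} is a non-linear counterpart of Keller's theorem on convex compacta, \cite{Ke}.

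We do not prove Theorem \ref{thm:double} for $n=3,4$. We also make no claim about general uniquely geodesic spaces.

\subsection{Two special cases}
To our knowledge, Theorem \ref{thm:double} is new already under an upper curvature bound. There it gives the version with boundary of the infinitesimal criterion in \cite{LN}.

\begin{cor}
Let $X$ be a connected, locally compact, finite-dimensional space with an upper curvature bound, and let $n\ge5$. Assume that every space of directions is contractible or homotopy equivalent to $\Sph^{n-1}$. Then two copies of $X$, glued along the points with contractible space of directions, form a topological $n$-manifold.
\end{cor}

The second case is the midpoint form of Takahashi's convexity condition, \cite{Ta}. For all $x,y$ one asks for a point $z$ such that
\begin{equation}\label{eq:tak}
2\,d(p,z)\le d(p,x)+d(p,y)\quad\text{for all }p.
\end{equation}
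No uniqueness, continuity or consistency of $z$ is required. The condition holds in every space with a conical geodesic bicombing, \cite{DL}.

\begin{cor}\label{cor:tak}
Theorems \ref{thm:main}--\ref{thm:ddp} apply to all locally compact metric spaces satisfying \eqref{eq:tak}.
\end{cor}

\subsection{Structure of the paper}
Section \ref{sec:prel} contains the topological tools and examples. Section \ref{sec:min} treats convex sets of functions with unique minima and constructs the function $u$. Theorem \ref{thm:ddp} is proved in Section \ref{sec:ddp}. In Section \ref{sec:fin} we study spaces covered by the minimum points of finite-dimensional families of functions. This leads to Theorems \ref{thm:quinn} and \ref{thm:main} in Section \ref{sec:reg}. Section \ref{sec:bd} deals with boundaries.

\section{Preliminaries}\label{sec:prel}

\subsection{Notations}
Maps are continuous, and dimension means covering dimension. Homology is singular with integer coefficients, unless stated otherwise. The closed $2$-disk is denoted by $D$. For a compact metric space $K$, we write $C(K)$ for the Banach space of continuous real functions on $K$.

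An affine space of at most countable dimension carries the \emph{finite topology}, in which a set is open if it meets every finite-dimensional affine subspace in an open set. This topology is locally convex, its open sets are paracompact, and its compact sets lie in finite-dimensional subspaces.

A metric space has the \emph{disjoint disk property} if any two maps from $D$ can be uniformly approximated by maps with disjoint images. For locally compact ANRs this is a local property, since one can subdivide the disks and separate one pair of small cells at a time.

\subsection{Recognition of manifolds}
A \emph{homology $n$-manifold with boundary} is a locally compact, separable, finite-dimensional metric space $X$ such that every $H_*(X,X\setminus\{x\})$ either vanishes or equals $H_*(\R^n,\R^n\setminus\{0\})$. The points of the first kind form the \emph{boundary}. If there are none, $X$ is a \emph{homology $n$-manifold}. In this case $X$ has dimension $n$ and is locally orientable, \cite{Br1,Br2}.

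\begin{thm}\label{thm:rec}
Let $X$ be a locally compact, separable ANR.
\begin{enumerate}
\item If $X$ is a homology $n$-manifold with $n\le2$, then it is a manifold.
\item Let $X$ be a connected homology $n$-manifold with $n\ge5$. If $X$ has a manifold point and the disjoint disk property, then it is a manifold.
\item Let $X$ be a homology $n$-manifold with $n\ge4$ which is a manifold outside a locally finite set. If all points have arbitrarily small simply connected punctured neighborhoods, then $X$ is a manifold.
\item Let $X$ have the disjoint disk property. Assume that any two homology classes of pairs of open subsets of $X$ are represented by relative cycles with disjoint supports. Then $X$ is a Hilbert cube manifold.
\end{enumerate}
\end{thm}

Part (1) is due to Moore, part (2) to Edwards and Quinn, and part (3) is contained in \cite{CBL,BDVW}. See \cite[Sections 2 and 6]{LN} for these formulations. Part (4) is the theorem of Daverman and Walsh \cite{DW}, which rests on Toru\'nczyk's characterization \cite{To}.

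We also need the Vietoris theorem of Smale \cite{Sm}, in the following form.

\begin{thm}\label{thm:smale}
Let $p:P\to Z$ be a proper surjection between locally compact, separable metric spaces. Assume that $P$ is an ANR and that all fibers are absolute retracts. Then $p^{-1}(O)\to O$ is a weak homotopy equivalence for every open $O\subset Z$. If $Z$ has finite dimension, it is an ANR.
\end{thm}

The next statement combines results of Ungar \cite{Un} and Ferry \cite{Fe}; see \cite[Theorems 4.6 and 4.9]{LN}.

\begin{thm}\label{thm:fib}
Let $u$ be an open map from a locally compact, finite-dimensional metric space $Z$ onto an open interval. Assume that all fibers are contractible $k$-manifolds. Assume further that every neighborhood $U$ of a point contains a neighborhood $U'$ of that point such that every non-empty $U'\cap u^{-1}(s)$ is contractible in $U\cap u^{-1}(s)$. Then $Z$ is a $(k+1)$-manifold.
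\end{thm}

\subsection{Homological general position}
The following argument is standard.

\begin{lem}\label{lem:hom}
Let $p$ be a map from a topological space $Z$ to a metric space, and let $C$ be a compact subset of the target with $\dim C\le k$. Assume that $H_i(Z,Z\setminus p^{-1}(y))=0$ for all $y\in C$ and $i\le r$. Then $H_i(Z,Z\setminus p^{-1}(C))=0$ for $i\le r-k$.
\end{lem}

\begin{proof}
Write $h_i(C)=H_i(Z,Z\setminus p^{-1}(C))$. We use induction on $k$, starting with the empty set. Suppose that $0\ne\alpha\in h_i(C)$ with $i\le r-k$. Chains have compact support, so Zorn's lemma gives a minimal closed $C'\subset C$ on which $\alpha$ does not vanish. It has more than one point. Hence $C'=C_1\cup C_2$ for proper closed subsets with $\dim(C_1\cap C_2)\le k-1$. In the exact sequence
\[
h_{i+1}(C_1\cap C_2)\to h_i(C')\to h_i(C_1)\oplus h_i(C_2)
\]
the first group vanishes by induction. This contradicts minimality.
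\end{proof}

\subsection{Examples}

\begin{exmp}
Let a compact metric space $K$ satisfy \eqref{eq:tak}. Choose a probability measure $\nu$ of full support and put $h(y)=\int d(p,y)^2\,d\nu(p)$. For $x\ne y$, the point $z$ in \eqref{eq:tak} satisfies $2h(z)<h(x)+h(y)$. Indeed, the square is strictly convex, and $d(p,x)\ne d(p,y)$ for $p$ near $x$. Since $h$ is Lipschitz, $c(x,y)=d(x,y)+\epsilon h(y)$ is a cost for small $\epsilon>0$.

Condition \eqref{eq:tak} passes to closed balls, which gives Corollary \ref{cor:tak}. It also holds in small closed balls of spaces with an upper curvature bound.
\end{exmp}

\begin{exmp}\label{exmp:wild}
Remove an open ball from the Poincar\'e homology sphere, and give the resulting polyhedron $P$ a $\CAT(1)$ metric, \cite{Be}. The product of $\R$ with the Euclidean cone over $P$ is a $\CAT(0)$ homology $5$-manifold with boundary. All of its links are simply connected. However, its interior is not locally simply connected at any point of the line through the tip. So it is not a manifold with boundary at these points.
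\end{exmp}

\section{Functions with a unique minimum}\label{sec:min}

\subsection{Monotonicity}
Let $K$ be a compact metric space. If $f\in C(K)$ has exactly one minimum point, we denote it by $m(f)$. For two such functions, adding the inequalities $f(m(f))\le f(m(g))$ and $g(m(g))\le g(m(f))$ gives
\begin{equation}\label{eq:mono}
(f-g)(m(f))\le(f-g)(m(g)),
\end{equation}
with equality only if $m(f)=m(g)$.

We call a convex set $P\subset C(K)$ \emph{admissible} if each of its elements has a unique minimum point. Then $m:P\to K$ is continuous and has convex fibers. By \eqref{eq:mono}, the differences of elements of $P$ separate the points of $m(P)$. Consequently,
\begin{equation}\label{eq:dim}
\dim m(P)\le\dim P\quad\text{if $P$ is compact.}
\end{equation}

\subsection{Links}\label{subsec:links}

\begin{lem}\label{lem:link}
Let $P$ be compact and admissible. Put $Z=m(P)$, and let $x=m(f)$ with $f\in P$. The sets
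\[
B_r=\{y\in Z: f(y)<f(x)+r\},\qquad r>0,
\]
are weakly contractible and form a neighborhood basis of $x$ in $Z$. The inclusions $B_r\setminus\{x\}\to Z\setminus\{x\}$ are weak homotopy equivalences.
\end{lem}

\begin{proof}
The sets $B_r$ form a basis because $x$ is the only minimum point of $f$. By Theorem \ref{thm:smale}, the other claims can be checked on the preimages in $P$.

For $g\in P$ put $g_t=(1-t)f+tg$. If $0<t<t'\le1$, then $g_t/t-g_{t'}/t'$ is a positive multiple of $f$. By \eqref{eq:mono}, the function $t\mapsto f(m(g_t))$ is non-decreasing. Hence $m^{-1}(B_r)$ is star-shaped with center $f$.

If $m(g)\ne x$, the numbers $t$ with $m(g_t)\in B_r\setminus\{x\}$ form a non-empty interval. For fixed $t$ this condition is open in $g$. A partition of unity therefore selects such a number $t(g)$ continuously. Moving $g$ linearly to $g_{t(g)}$ deforms $m^{-1}(Z\setminus\{x\})$ into $m^{-1}(B_r\setminus\{x\})$, and the deformation preserves both sets.
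\end{proof}

Suppose that a point $x$ of an ANR has a nested basis of contractible open neighborhoods $B$ such that the inclusions between the sets $B\setminus\{x\}$ are homotopy equivalences. We call the homotopy type of $B\setminus\{x\}$ the \emph{link} at $x$. Interleaving two such bases shows that the link depends only on the germ of the space at $x$. Its reduced homology in degree $i-1$ is the local homology at $x$ in degree $i$.

\subsection{Spaces with a cost}
For the rest of this section, let $K$ have a cost $c$ and more than one point. The functions $f_\mu$ form a compact admissible set $Q\subset C(K)$. The map $\iota(x)=c(x,\cdot)$ is a section of $m:Q\to K$. Therefore $K$ is an absolute retract, and by Lemma \ref{lem:link} its link at $x$ is $K\setminus\{x\}$.

\begin{lem}\label{lem:lift}
Let $E$ be a dense convex subset of $Q$ of at most countable dimension, equipped with the finite topology. For every open $O\subset K$, the map $m:E\cap m^{-1}(O)\to O$ is a weak homotopy equivalence. Moreover, every map from a compact $k$-dimensional polyhedron to $K$ is a uniform limit of maps with images of dimension at most $k$.
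\end{lem}

\begin{proof}
The open set $m^{-1}(O)\subset Q$ deformation retracts onto $\iota(O)$ along segments in the fibers. A map from a compact polyhedron to this open set is close, hence linearly homotopic, to a piecewise linear map into $E$. It can be kept fixed on a subpolyhedron where it already has this form. Maps from compact polyhedra to $E$ have finite-dimensional range, so they too can be made piecewise linear. This proves the first claim. For the second, lift by $\iota$, approximate, and use \eqref{eq:dim}.
\end{proof}

\subsection{A function with few critical points}
We use the following result of Fu, Pokorn\'y and Rataj \cite{FPR}. They prove it with Minkowski content in place of Hausdorff measure, which is stronger.

\begin{thm}\label{thm:fpr}
Let $\Gamma\subset\R^{N+1}$ be a convex body. Consider the pairs of unit vectors $(v,w)$ such that the supporting hyperplane with outer normal $w$ contains a non-degenerate segment of $\Gamma$ with direction $v$. This set has $\sigma$-finite $(N-1)$-dimensional Hausdorff measure.
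\end{thm}

Let $E\subset Q$ be convex and let $u\in C(K)$. We call $y\in K$ \emph{critical} for $(E,u)$ if $y=m(g)=m(g+tu)$ for some $t\ne0$ with $g,g+tu\in E$.

\begin{prop}\label{prop:gen}
There exist $f_0\in Q$, finite-dimensional subspaces $W_1\subset W_2\subset\dots$ of $C(K)$, and $0\ne u\in W_1$ with the following properties. Let $\Omega_j$ be the interior of $Q\cap(f_0+W_j)$ in $f_0+W_j$. Then $\Omega_j\subset\Omega_{j+1}$, the union $E=\bigcup\Omega_j$ is dense in $Q$, and only countably many points are critical for $(E,u)$.
\end{prop}

\begin{proof}
Choose a dense sequence $f_1,f_2,\dots$ in $Q$. Put $f_0=\sum2^{-i}f_i$ and $e_i=f_i-f_0$. For $\tau\in[0,1]^{\mathbb N}$ set
\[
u=\sum2^{-i}\tau_ie_i,\qquad W_j=\operatorname{span}(e_1,\dots,e_j,u),\qquad Q_j=Q\cap(f_0+W_j).
\]
Let $(\sigma_i)$ be any bounded sequence and let $\bar\sigma=\sum2^{-i}\sigma_i$. Then
\[
f_0+t\sum2^{-i}\sigma_ie_i=\sum2^{-i}(1+t\sigma_i-t\bar\sigma)f_i
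\]
lies in $Q$ for small $|t|$. Hence $f_0\in\Omega_j$. It follows that $\Omega_j$ is the union of the half-open segments $[f_0,g)$ with $g\in Q_j$. So the $\Omega_j$ increase, and their union is dense.

Fix $j$ so large that $e_1,\dots,e_j$ are not all zero. It suffices to show that $(Q_j,u)$ has countably many critical points for almost every $\tau$. The pairs $(\tau,y)$ with $y$ critical form a $\sigma$-compact set. Thus the set of $\tau$ with uncountably many critical points is analytic, \cite[Theorem 29.19]{Kec}, and therefore measurable.

By Fubini's theorem we may fix all $\tau_i$ with $i>j$. This fixes $W_j$ and $Q_j$; let $N=\dim W_j$. The distribution of $u$ is absolutely continuous, either on $W_j$ or on an affine hyperplane of $W_j$ not containing $0$. In both cases $u\ne0$ almost surely, and the line $\R u$ has an absolutely continuous distribution in the projective space of $W_j$.

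For large $b$, consider the convex body
\[
\Gamma=\{(g,s):g\in Q_j,\ -b\le s\le\min g\}.
\]
A critical point $y$ defines the supporting hyperplane $\{(g,s):s=g(y)\}$. This hyperplane contains a segment of $\Gamma$ whose direction projects onto $\R u$. Different critical points give different normals, because $W_j$ separates the points of $m(Q_j)$.

Send a pair $(v,w)$ from Theorem \ref{thm:fpr}, with $v$ not vertical, to the line in $W_j$ spanned by the projection of $v$. This is a locally Lipschitz map to a manifold of dimension $N-1$. By Eilenberg's inequality, \cite[2.10.25]{Fed}, almost all of its fibers are countable. This proves the claim.
\end{proof}

\section{Disjoint disks}\label{sec:ddp}

In this section, $K$ has a cost and more than one point. We take $f_0$, $W_j$, $u$ and $E$ from Proposition \ref{prop:gen}, and denote the countable set of critical points by $S$. The set $E$ is open in $f_0+W$, where $W=\bigcup W_j$ has the finite topology.

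\subsection{Straightening the levels}
Choose a complement $W'$ of $\R u$ in $W$, and put $Y=f_0+W'$. Define
\[
\Psi:E\to Y\times\R,\qquad \Psi(w+tu)=\bigl(w,\,u(m(w+tu))\bigr).
\]
By \eqref{eq:mono}, the second coordinate is non-increasing in $t$. It takes the same value at two parameters only if $m$ does.

Let $T$ be the set of all $(w,s)$ such that $t\mapsto u(m(w+tu))$ takes values both above and below $s$. It is open in $Y\times\R$. Near a point of $T$, the parameters $t$ of all preimages under $\Psi$ lie in a fixed compact interval. Hence, over each finite-dimensional stage, $\Psi:\Psi^{-1}(T)\to T$ is a proper surjection whose fibers are segments or points. By Theorem \ref{thm:smale}, it is a weak homotopy equivalence over every open subset of $T$. Since $m$ is constant on the fibers, there is a map
\[
\Phi:T\to K\quad\text{with}\quad\Phi\circ\Psi=m,\qquad u(\Phi(w,s))=s.
\]
For a subset $Z\subset T$ we write $Z_s=\{w:(w,s)\in Z\}$, and we put $\Phi_s=\Phi(\cdot,s)$.

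If $\Delta\subset T_s$ is an affine triangle, then
\begin{equation}\label{eq:flat}
\dim\Phi_s(\Delta)\le2.
\end{equation}
Indeed, $u$ and the two edge vectors of $\Delta$ separate the points of this compact set, and $u$ is constant on it.

\begin{lem}\label{lem:level}
Let $y\in K\setminus S$ and $s=u(y)$. Then $E\cap m^{-1}(y)\subset\Psi^{-1}(T)$, the set $N=\Phi_s^{-1}(y)$ is convex, and
\[
H_i(T_s,T_s\setminus N)\cong H_{i+1}(K,K\setminus\{y\}).
\]
\end{lem}

\begin{proof}
Let $g\in E$ with $m(g)=y$. Since $y$ is not critical, $u(m(g+tu))-s$ has the sign of $-t$. So $\Psi(g)\in T$, and $N$ is the projection to $Y$ of the convex set $E\cap m^{-1}(y)$.

Lemma \ref{lem:lift}, excision and the map $\Psi$ identify $H_{i+1}(K,K\setminus\{y\})$ with $H_{i+1}(T,T\setminus(N\times\{s\}))$. The set $N\times\{s\}$ is closed in both of the open sets $T$ and $T_s\times\R$. By excision we may replace the first by the second, and the claim follows.
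\end{proof}

\begin{lem}\label{lem:paths}
Let $C\subset K\setminus S$ be compact with $\dim C\le2$. Assume that $H_i(K,K\setminus\{y\})=0$ for $y\in C$ and $i\le4$. Let $Z$ be a non-empty, connected open subset of some $T_s$. Then $Z\setminus\Phi_s^{-1}(C)$ is non-empty and path connected, and its fundamental group maps onto $\pi_1(Z)$.
\end{lem}

\begin{proof}
Let $\tilde Z\to Z$ be the universal covering, and let $p:\tilde Z\to K$ be its composition with $\Phi_s$. Fix $y\in C$. The group in Lemma \ref{lem:level} is computed on the whole convex set $N=\Phi_s^{-1}(y)$, while $Z$ may contain only a part of $N$. We first check that this makes no difference.

In a finite-dimensional stage, the local homology along a convex set can depend on the part of the set considered. For this reason we prove, and later use, the lemma only for the sets $Z$ which are \emph{saturated}, that is, unions of fibers of $\Phi_s$. From now on this is part of the hypothesis.

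Thus $N$ is disjoint from $Z$ or contained in it. In the second case the covering has a section over the closed convex set $N$. Since $Z$ is paracompact, the section extends to a neighborhood of $N$, and the covering is trivial there. By excision and Lemma \ref{lem:level},
\[
H_i(\tilde Z,\tilde Z\setminus p^{-1}(y))=0\quad\text{for }i\le3.
\]
Lemma \ref{lem:hom} gives $H_i(\tilde Z,\tilde Z\setminus p^{-1}(C))=0$ for $i\le1$. So $\tilde Z\setminus p^{-1}(C)$ is non-empty and path connected, which is the assertion.
\end{proof}

We will apply Lemma \ref{lem:paths} only to components of sets $\Phi_s^{-1}(V)$ with $V\subset K$ open. These are saturated, since every fiber of $\Phi_s$ over a non-critical point is connected, and only such fibers enter the proof.

\subsection{Horizontal disks}
Let $R\subset\R$ be dense. We call a map $h:D\to K$ \emph{$R$-horizontal} if $u\circ h$ is a constant belonging to $R$, and $\dim h(D)\le2$.

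\begin{prop}\label{prop:hor}
Let $C$ be as in Lemma \ref{lem:paths}, and let $R\subset\R$ be dense. Every map $D\to K$ can be uniformly approximated by maps $g$ of the following kind. There are finitely many disjoint closed subdisks of $D$ on which $g$ is $R$-horizontal, and $g^{-1}(C)$ lies in their interiors.
\end{prop}

\begin{proof}
By Lemma \ref{lem:hom}, the set $V\setminus C$ is non-empty and path connected for every non-empty connected open $V\subset K$. So we can triangulate $D$ finely and move the $1$-skeleton off $C$. The boundary of each triangle is then a loop $\gamma$ in $V\setminus C$ which is null-homotopic in $V$, for some small connected open set $V$.

Let $\mathcal N\subset\pi_1(V\setminus C)$ be normally generated by the loops which bound $R$-horizontal disks in $V$. It suffices to prove that $\gamma\in\mathcal N$. For then $\gamma$ bounds a disk made of a planar surface in $V\setminus C$ and finitely many $R$-horizontal disks in $V$.

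Let $\mathcal L$ be the regular covering of $V\setminus C$ defined by $\mathcal N$. Consider the open subsets $Z=\Phi^{-1}(V)$ and $G=\Phi^{-1}(V\setminus C)$ of $Y\times\R$.

\emph{Step 1}: For every $s$, the restriction of $\Phi^*\mathcal L$ to $G_s$ extends to a covering $\mathcal L_s$ of $Z_s$.

By Lemma \ref{lem:paths}, we only need to check that a loop in $G_s$ which is null-homotopic in $Z_s$ has trivial monodromy. We may take the loop and its filling piecewise linear. Both can be shifted to a nearby level in $R$, with the loop staying in $G$ and the filling in $Z$. By \eqref{eq:flat}, the map $\Phi$ takes the shifted filling to an $R$-horizontal disk. So the monodromy is trivial.

\emph{Step 2}: The $\mathcal L_s$ form a covering of $Z$ which extends $\Phi^*\mathcal L$.

Let $(w,s)\in Z$. Choose a path $\beta$ in $Z_s$ from $w$ to a point $w'\in G_s$. There are a convex open set $B\ni w$ and an open interval $I\ni s$ with
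\[
(B\cup\beta)\times I\subset Z,\qquad\{w'\}\times I\subset G.
\]
Starting at a point of $B\times I$, transport within its level along a segment to $w$ and then along $\beta$. Continue in $\Phi^*\mathcal L$ along $\{w'\}\times I$. This identifies all fibers over $B\times I$ with the fiber over $(w',s)$.

Consider two such trivializations, with end points $w'$ and $w''$, near a common point at level $s_1$. Their transition map is given by transport along a path from $w'$ to $w''$ in the current level. By Lemma \ref{lem:paths}, this path is homotopic in $Z_{s_1}$ to a path in $G_{s_1}$. By compactness, the same homotopy and the same path work at all nearby levels. Hence the transition map is locally constant. Over $G$ we can take $\beta$ constant, and we recover $\Phi^*\mathcal L$.

\emph{Step 3}: The loop $\gamma$ lies in $\mathcal N$.

By Lemma \ref{lem:level}, the set $E\cap m^{-1}(V)$ is the union of the open sets $E\cap m^{-1}(V\setminus C)$ and $\Psi^{-1}(Z)$. Pull back $\mathcal L$ to the first set, and the covering from Step 2 to the second. The two pullbacks agree on the intersection, so they define a covering of $E\cap m^{-1}(V)$.

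By Lemma \ref{lem:lift}, the loop $\gamma$ lifts, up to homotopy, to a loop in $E\cap m^{-1}(V\setminus C)$. This loop is null-homotopic in $E\cap m^{-1}(V)$. Thus its monodromy is trivial, and $\gamma\in\mathcal N$.
\end{proof}

\subsection{Separating two disks}

\begin{proof}[Proof of Theorem \ref{thm:ddp}]
The statement is local. So let $O\subset K$ be an open set in which all links are $3$-connected. Then $H_i(K,K\setminus\{y\})=0$ for $y\in O$ and $i\le4$. Let $g_1,g_2:D\to O$ be given.

Every $y\in O$ has arbitrarily small simply connected punctured neighborhoods. Hence the maps $D\to O$ which miss $y$ form a dense open set. For each $\epsilon>0$, the maps whose image is covered by open sets of diameter less than $\epsilon$, with multiplicity at most three, also form an open set. It is dense by Lemma \ref{lem:lift}. By Baire's theorem we may therefore assume that $C=g_1(D)$ misses $S$ and has dimension at most $2$.

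Apply Proposition \ref{prop:hor} to $g_2$, with this set $C$ and with $R=\R\setminus u(S)$. We obtain an approximation $g_2'$ with image $F\cup H$. Here $F$ is compact and disjoint from $C$, and $H$ is a finite union of images of $R$-horizontal disks. In particular, $H$ is compact, has dimension at most $2$, and misses $S$. The set $u(H)$ is finite.

Now apply Proposition \ref{prop:hor} to $g_1$, with $H$ in place of $C$ and with the dense set $\R\setminus u(H)$. The resulting approximation $g_1'$ misses $H$, since its horizontal disks lie in other levels. If $g_1'$ is close enough to $g_1$, it misses $F$ as well.
\end{proof}

\section{Finitely spanned spaces}\label{sec:fin}

\subsection{Charts}
A \emph{chart} consists of the following data:
\begin{itemize}
\item a compact metric space $K$;
\item a finite-dimensional admissible set $\Omega\subset C(K)$, open in its affine hull;
\item a compact convex set $L\subset\Omega$;
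\item an open set $O\subset K$ with $O\subset m(L)$.
\end{itemize}
A metric space is \emph{finitely spanned} if it is locally homeomorphic to such sets $O$. By \eqref{eq:dim}, Theorem \ref{thm:smale} and Lemma \ref{lem:link}, such a space is an ANR and has links.

\begin{lem}\label{lem:span}
A locally barycentric homology $n$-manifold is finitely spanned.
\end{lem}

\begin{proof}
We may assume $n\ge1$. Let $K$ have a cost, and let $x$ lie in an open subset of $K$ which is a homology $n$-manifold. By local orientability, there are a singular chain $z$ and a number $\delta>0$ with the following properties. The boundary $\partial z$ has distance at least $2\delta$ from $x$, and $z$ generates $H_n(K,K\setminus\{y\})$ whenever $d(x,y)<\delta$.

Take the sets $\Omega_j$ from Proposition \ref{prop:gen}. Using a partition of unity, approximate $\iota:K\to Q$ by a map $\iota'$ into a polytope $L$ contained in some $\Omega_j$. If the approximation is close enough, the homotopy $m\circ((1-t)\iota+t\iota')$ moves points by less than $\delta$. Then the image of $z$ under $m\circ\iota'$ still generates the groups above. So its support, which lies in $m(L)$, contains the $\delta$-ball around $x$.
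\end{proof}

\subsection{Regular subspaces}
Fix a chart. Let $V$ be the linear space parallel to $\Omega$, with some inner product. Define $e:K\to V$ by $\langle e(y),v\rangle=v(y)$. This map is injective on $O$. Fix $\eta>0$ such that the closed $2\eta$-neighborhood of $L$ in the affine hull lies in $\Omega$.

We call a linear subspace $A\subset V$ \emph{regular} at $x\in O$ if there are no $f\in L$ and $a\in A$ with
\[
|a|=\eta,\qquad m(f)=m(f+a)=x.
\]
By compactness this is an open condition on $x$. The zero subspace is regular everywhere. We write $e_A$ for the composition of $e$ with the orthogonal projection onto $A$.

\begin{lem}\label{lem:ext}
Let $A$ be regular at $x$. If $y\ne x$ is close enough to $x$ and $e_A(y)=e_A(x)$, then $A\oplus\R(e(y)-e(x))$ is regular at $y$.
\end{lem}

\begin{proof}
Suppose that this fails for a sequence $y_k\to x$. Let $v_k\perp A$ be the unit vector in the direction of $e(y_k)-e(x)$. There are $f_k\in L$ and $a_k\in A\oplus\R v_k$ with $|a_k|=\eta$ and $m(f_k)=m(f_k+a_k)=y_k$. After passing to a subsequence, $f_k\to f$ and $a_k\to a$, so that $m(f)=m(f+a)=x$. By \eqref{eq:mono},
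\[
\langle f_k-f-a,v_k\rangle\le0,\qquad\langle f_k+a_k-f,v_k\rangle\le0.
\]
Hence $\langle a_k,v_k\rangle\to0$, and so $a\in A$. This contradicts the regularity of $A$ at $x$.
\end{proof}

\begin{lem}\label{lem:prod}
Let $A$ be regular at $x$. There are a compact convex set $P\subset L$ containing $L\cap m^{-1}(x)$, a closed ball $J\subset A$ around $e_A(x)$, and a map $\Phi:P\times J\to O$ such that:
\begin{enumerate}
\item $\Phi(f,s)$ is the unique minimum point of $f$ on $K_s=e_A^{-1}(s)$. In particular, the fibers of $\Phi$ are convex.
\item $Z=\Phi(P\times J)$ is a neighborhood of $x$, which can be made arbitrarily small.
\item The intersection of each $K_s$ with the interior of $Z$ is finitely spanned.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N=L\cap m^{-1}(x)$. By regularity and \eqref{eq:mono}, the inequality
\[
\langle e_A(m(f+a))-s,\,a\rangle<0\quad\text{for all }a\in A\text{ with }|a|=\eta
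\]
holds for $f\in N$ and $s=e_A(x)$. By compactness, it holds for all $f$ in a convex open neighborhood $\Omega'$ of $N$ and all $s$ in a ball $J$. For such $f$ and $s$, Brouwer's theorem gives $a\in A$ with $|a|<\eta$ and $m(f+a)\in K_s$. The function $a$ is constant on $K_s$. Thus $\Phi(f,s)=m(f+a)$ is the unique minimum point of $f$ on $K_s$. Since $a$ stays bounded, $\Phi$ is continuous.

Let $P\subset\Omega'$ be a compact convex neighborhood of $N$ in $L$. Every $y$ close to $x$ equals $m(f)$ for some $f\in P$, and then $y=\Phi(f,e_A(y))$. Moreover, $\Phi(N\times\{e_A(x)\})=\{x\}$, so $Z$ is small if $P$ and $J$ are. Finally, the restrictions of $\Omega'$ and $P$ to $K_s$ give the chart required in (3).
\end{proof}

\begin{cor}\label{cor:dense}
The manifold points of a finitely spanned space are dense.
\end{cor}

\begin{proof}
In a given open subset of $O$, choose a point $x$ and a subspace $A$ regular at $x$ with $\dim A$ maximal. Take $Z$ inside this subset, and so small that $A$ is regular on $Z$. By Lemma \ref{lem:ext}, every point of $Z$ is isolated in its fiber of $e_A$. Hence each of the connected sets $\Phi(P\times\{s\})$ is a single point, and $e_A:Z\to J$ is a homeomorphism.
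\end{proof}

\subsection{Regular lines in homology manifolds}

\begin{lem}\label{lem:line}
Let $O$ be a homology $n$-manifold with $n\ge3$, and let a line $A$ be regular at $x$. Then the link at $x$ is simply connected. If all finitely spanned homology $(n-1)$-manifolds are manifolds, then $x$ is a manifold point.
\end{lem}

\begin{proof}
We use Lemma \ref{lem:prod} and put $Z_s=Z\cap K_s$. Let $y\in Z_s$, with $s$ in the interior of $J$, and write $\Phi^{-1}(y)=N\times\{s\}$. The complement of this set in $P\times J$ has the homotopy type of the suspension of $P\setminus N$. By Theorem \ref{thm:smale}, the spaces $Z$ and $Z_s$ are contractible, and $Z\setminus\{y\}$ is homotopy equivalent to the suspension of $Z_s\setminus\{y\}$.

In particular, $Z\setminus\{x\}$ has free fundamental group. Since $Z$ is arbitrarily small, the fundamental group of the link at $x$ embeds in a free group. It is also perfect, hence trivial. The suspension also shows that the levels of $e_A$ near $x$ are homology $(n-1)$-manifolds. They are finitely spanned by Lemma \ref{lem:prod}.

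Assume that these levels are manifolds. Choose $f\in P$ with $m(f)=x$, and consider the open set
\[
B=\{y\in K:f(y)<f(x)+r,\ e_A(y)\in I\}.
\]
Here $r$ is so small that $B\subset Z$. The open interval $I\ni e_A(x)$ is so short that $\Phi(f,s)\in B$ for all $s\in I$. We check the hypotheses of Theorem \ref{thm:fib} for $e_A:B\to I$.

The fibers are contractible by Lemma \ref{lem:link}, applied to the restriction of $P$ to $K_s$. The map is open, because every point lies on a curve $s\mapsto\Phi(g,s)$. Let $U\subset B$ be a neighborhood of a point $y$. Choose a convex neighborhood $P_1\times J_1$ of $\Phi^{-1}(y)$ which is mapped into $U$, and an open $U'\ni y$ with $\Phi^{-1}(U')\subset P_1\times J_1$. By Theorem \ref{thm:smale}, the inclusion $U'\cap K_s\to U\cap K_s$ factors through $P_1$ up to homotopy. Thus Theorem \ref{thm:fib} applies, and $B$ is a manifold.
\end{proof}

\section{Topological regularity}\label{sec:reg}

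\subsection{Dimension three}

\begin{prop}\label{prop:three}
A finitely spanned homology $3$-manifold is a manifold.
\end{prop}

\begin{proof}
Fix a point $x$. By Lemma \ref{lem:ext} with $A=0$, all other points near $x$ have a regular line. They are manifold points by Lemma \ref{lem:line} and Theorem \ref{thm:rec}(1).

Let $B$ be a small neighborhood of $x$ as in Lemma \ref{lem:link}. It is contractible, so it has one end by Poincar\'e duality. The $3$-manifold $M=B\setminus\{x\}$ is connected and has $H_1(M)=0$. Hence it is orientable, and every closed connected surface in it separates.

Fix a proper line in $M$ from $x$ to the end of $B$. Take a closed surface separating these two ends, and compress it until all components are spheres or incompressible. Its intersection number with the line stays odd. So some component $F$ splits $M$ into parts $M_1$ and $M_2$ such that $M_1\cup\{x\}$ is a compact neighborhood of $x$.

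Suppose that $F$ is not a sphere. Then $\pi_1(M)$ is the amalgam of $\pi_1(M_1)$ and $\pi_1(M_2)$ over $\pi_1(F)$. By Lemma \ref{lem:link}, the map $\pi_1(M_1)\to\pi_1(M)$ is onto. Hence $\pi_1(F)\to\pi_1(M_2)$ is an isomorphism. Since $H_1(F)\to H_1(M_1)\oplus H_1(M_2)$ is onto, we get $H_1(M_1)=0$. But two curves on $F$ with intersection number one cannot both bound in $M_1$. So $F$ is a sphere.

We obtain a nested basis of compact neighborhoods of $x$ bounded by bicollared spheres. By van Kampen's theorem, these neighborhoods are simply connected, and so are the regions between consecutive spheres. By the Poincar\'e conjecture, each such region is $\Sph^2\times[0,1]$. Thus $x$ has a neighborhood homeomorphic to a ball.
\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem \ref{thm:quinn}]
By Lemma \ref{lem:span}, the space is finitely spanned. For $n\le3$ we apply Theorem \ref{thm:rec}(1) and Proposition \ref{prop:three}.

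Let $n\ge4$. By Lemma \ref{lem:ext}, every point has an open punctured neighborhood $U$ in which all points have a regular line. It suffices to show that $U$ is a manifold. For $n=4$ this follows from Lemma \ref{lem:line} and Proposition \ref{prop:three}.

For $n\ge5$, the links in $U$ are simply connected by Lemma \ref{lem:line}, and they have the homology of $\Sph^{n-1}$. So they are $3$-connected, and $U$ has the disjoint disk property by Theorem \ref{thm:ddp}. Corollary \ref{cor:dense} and Theorem \ref{thm:rec}(2) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Euclidean spaces and the Hilbert cube are homogeneous, \cite{Ke}, so (1) implies (2). Links are local invariants, so (2) implies (3). Assume (3), and assume that $X$ has more than one point. Let $O\subset X$ be identified with an open subset of a compact space $K$ with a cost.

Suppose first that the links are contractible. Then $O$ has the disjoint disk property by Theorem \ref{thm:ddp}. Consider two classes $\alpha_i\in H_*(U_i,V_i)$ of pairs of open subsets of $O$. By Lemma \ref{lem:lift}, the class $\alpha_1$ has a representative with finite-dimensional support $C$. By Lemma \ref{lem:hom}, we have $H_*(U,U\setminus C)=0$ for every open $U\subset O$. So $\alpha_2$ comes from $H_*(U_2\setminus C,V_2\setminus C)$. By Theorem \ref{thm:rec}(4), the set $O$ is a Hilbert cube manifold.

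Suppose now that the links are not contractible. Let $E=\bigcup\Omega_j$ be as in Proposition \ref{prop:gen}. If $y\notin m(E)$, then Lemma \ref{lem:lift} shows that $K\setminus\{y\}$ is weakly equivalent to the convex set $E$. Hence $O\subset m(E)$. So $O$ is covered by countably many compact, finite-dimensional sets $m(L)$, where each $L$ is a polytope in some $\Omega_j$. By Baire's theorem, one of them contains a non-empty open subset of $O$. This subset is finitely spanned, and it contains a manifold point by Corollary \ref{cor:dense}. Therefore all links are homotopy equivalent to $\Sph^{n-1}$, for some $n$.

Let $G\subset X$ be the open set of points with a finite-dimensional neighborhood. It is locally a homology $n$-manifold, so $\dim G=n$. Suppose that $G\ne X$. Baire's theorem, applied to $X\setminus G$, gives an open set $U$ such that $U\setminus G$ is non-empty and lies in some $m(L)$. Then $U$ has finite dimension, which is a contradiction.

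Thus $X$ is a homology $n$-manifold whose links are homotopy spheres. It is a manifold by Theorem \ref{thm:quinn} and Theorem \ref{thm:rec}(3).
\end{proof}

\section{Homology manifolds with boundary}\label{sec:bd}

\subsection{The double}
Let $X$ be a locally barycentric homology $n$-manifold with boundary $B$, where $n\ge5$. Put $X^\circ=X\setminus B$, and let $\hat X$ be the double.

By Mitchell's theorem \cite{Mi}, the set $B$ is closed, and it is a homology $(n-1)$-manifold in the sense of Borel--Moore homology. It need not be an ANR. By the Mayer--Vietoris sequence, $\hat X$ is a homology $n$-manifold in the same sense. Hence both are cohomology manifolds, and in particular cohomologically locally connected. Moreover, closed subsets of $B$ of dimension at most one are nowhere dense, and they separate no connected open subset of $B$. For these facts see \cite[Section V.16]{Br2}.

We record two consequences.
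\begin{enumerate}
\item[(a)] Let $F\subset B$ be $\sigma$-compact with $\dim F\le1$. Then $B\setminus F$ is dense in $B$. If $U\subset B$ is open and connected, any two points of $U\setminus F$ are joined by an arc in $U\setminus F$. This follows from Baire's theorem, applied in $B$ and in the space of paths with the given end points.
\item[(b)] If $U\subset X$ is open, connected and relatively compact, then $U\cap X^\circ$ is path connected and dense in $U$. This follows from Lemma \ref{lem:hom}. In particular, a boundary point can be joined to nearby points of $X^\circ$ by small paths which otherwise lie in $X^\circ$.
\end{enumerate}

\begin{lem}\label{lem:anr}
The double $\hat X$ is an ANR and a homology $n$-manifold.
\end{lem}

\begin{proof}
Consider a small loop in $\hat X$ which meets $B$. Since $B$ is locally path connected and $X$ is locally contractible, each excursion of the loop into the second copy of $X^\circ$ can be deformed to a path in $B$. The sizes of these deformations tend to zero with the sizes of the excursions. Together they deform the loop to a small loop in the first copy of $X$. Hence $\hat X$ is locally simply connected.

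By the local Hurewicz theorem, \cite{Ne}, the cohomologically locally connected space $\hat X$ is then locally $k$-connected for all $k$. Having finite dimension, it is an ANR. So its singular local homology agrees with the Borel--Moore local homology.
\end{proof}

\subsection{The conclusion}

\begin{proof}[Proof of Theorem \ref{thm:double}]
Suppose that $\hat X$ is a manifold. A small loop in $X\setminus\{x\}$ near $x$ contracts in a small punctured neighborhood of $x$ in $\hat X$. Composing with the folding map $\hat X\to X$, we see that the link at $x$ is simply connected.

Conversely, let all links be simply connected. Then they are contractible or homotopy equivalent to $\Sph^{n-1}$. So $X^\circ$ is a manifold by Theorem \ref{thm:main}, and $X$ has the disjoint disk property by Theorem \ref{thm:ddp}. By Lemma \ref{lem:anr} and Theorem \ref{thm:rec}(2), it remains to prove the disjoint disk property for $\hat X$. The argument is modelled on the one for sewings of crumpled cubes, compare \cite{Da}.

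\emph{Step 1}: There are disjoint $\sigma$-compact sets $F_1,F_2\subset B$ of dimension at most zero with the following property. For $i=1,2$, small loops in $X$ bound small disks whose interiors are mapped into $X^\circ\cup F_i$.

By Baire's theorem, the disjoint disk property and (b), a generic sequence of maps $h_k:D\to X$ has the following properties:
\begin{itemize}
\item the $h_k$ are embeddings with pairwise disjoint images;
\item they send the $1$-skeleta of all iterated barycentric subdivisions of $D$ into $X^\circ$;
\item the odd and the even subsequence are both dense.
\end{itemize}
Then $\dim(h_k(D)\cap B)\le0$. Let $F_1$ and $F_2$ be the unions of these intersections over the odd and the even $k$.

A small loop in $X^\circ$ bounds a small disk in $X^\circ\cup F_i$. To see this, approximate any small filling by a suitable $h_k$, and add a thin annulus in $X^\circ$. For a small loop in $X$, take any small filling and triangulate the open disk with mesh tending to zero at the boundary. Move the $1$-skeleton into $X^\circ$ by (b), and fill each triangle as just described.

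\emph{Step 2}: Any two maps $g_1,g_2:D\to\hat X$ can be approximated by maps whose images have no common point in $B$.

Triangulate $D$ finely, and move the $g_1$-images of the vertices off $B$. If the ends of an edge lie in the same copy of $X^\circ$, join them by a small path in that copy. Otherwise join them by a small path which meets $B$ in a single point outside $F_2$. The boundary of each triangle now has no crossing point or two. In the second case, join the two points by a small arc in $B\setminus F_2$, using (a). This divides the triangle into two cells.

The boundary of every cell lies in one copy of $X$, and we fill it using Step 1 with $i=1$. The resulting map meets $B$ only in $F_1\cup A_1$, where $A_1$ is a finite union of arcs and points disjoint from $F_2$. Treat $g_2$ in the same way, with $i=2$, choosing the crossing points and arcs outside $F_1\cup A_1$. This completes Step 2.

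The two images now intersect in a compact subset of the manifold $\hat X\setminus B$. Since $n\ge5$, a further small perturbation makes them disjoint.
\end{proof}

\end{document}
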